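# Every ∞-topos is a category of sheaves on a site

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ∞-topos is equivalent to the ∞-category of sheaves for a Grothendieck topology on a small ∞-category. No hypercompletion or further localization is needed. It follows that the ∞-topoi are exactly the filtered colimits of presheaf ∞-categories in $\mathrm{Pr}^L$. We also show that the hypersheaves on any ordinary site are the sheaves on another ordinary site, and we extend the main theorem to $(\infty,n)$-categories. In contrast with Giraud's theorem, the site cannot in general be chosen to have pullbacks: parametrized spectra are a counterexample.

## 1. Introduction

Every Grothendieck topos is the category of sheaves on a site, and Street [St] proved the analogue for 2-toposes and stacks. Pronk and Warren [PW] construct the stacks on a site as a homotopy 2-category of prestacks. They suggest that every 2-topos should arise as a homotopy 2-category, and they name a theory of $(\infty,n)$-categories as a goal. This raises the question of whether stacks on sites account for all higher toposes. The difficulty already appears for $(\infty,1)$-categories.

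An *∞-topos* is an accessible left exact localization of a presheaf ∞-category $\mathrm{PSh}(D)$. If $\tau$ is a Grothendieck topology on a small ∞-category $D$, the presheaves that are local for the covering sieves form an ∞-topos $\mathrm{Sh}(D,\tau)$ [HTT, §6.2.2].

**Question.** Is every ∞-topos equivalent to some $\mathrm{Sh}(D,\tau)$?

### What was known

* For finite $n$, every $(n,1)$-topos is the category of $(n-1)$-truncated sheaves on a site with finite limits (Lurie [HTT, 6.4.1.5]).
* Every hypercomplete ∞-topos is the category of *hypersheaves* on a site (Toën–Vezzosi [TV, 3.8.3]).
* Every ∞-topos is a further, *cotopological*, localization of some $\mathrm{Sh}(D,\tau)$ (Lurie [HTT, 6.5.2.19]).

For fixed $D$, this further localization cannot be omitted. Anel–Biedermann–Finster–Joyal [ABFJ] and Stenzel [Sz] have therefore developed more general notions of sheaf and site. Lurie remarks in [HTT] that not every ∞-topos arises from a Grothendieck topology. However, the standard examples only concern localizations of a given presheaf category. To my knowledge the Question, in which $D$ may vary, has remained open; see [MO].

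### Results

**Theorem A.** *Every ∞-topos is equivalent to the ∞-category of sheaves on a small ∞-site. More precisely, let $\mathcal X\subseteq \mathrm{PSh}(D)$ be an accessible left exact localization. Then there are a functor $p:D'\to D$ of small ∞-categories and a Grothendieck topology $\tau$ on $D'$ such that $p^*$ restricts to an equivalence $\mathcal X\simeq \mathrm{Sh}(D',\tau)$.*

Let $\mathrm{Pr}^L$ be the ∞-category of presentable ∞-categories and colimit-preserving functors. The topologies we construct have a special form, which gives an analogue of Lazard's theorem on flat modules.

**Corollary B.** *The following conditions on a presentable ∞-category $\mathcal X$ are equivalent.*

1. *$\mathcal X$ is an ∞-topos.*
2. *$\mathcal X$ is the intersection of a downward directed family of open subtopoi of a presheaf ∞-topos.*
3. *$\mathcal X$ is a small filtered colimit in $\mathrm{Pr}^L$ of presheaf ∞-categories.*

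**Theorem C.** *If $D$ is an ordinary category, then $D'$ in Theorem A can be taken to be an ordinary category. In particular, the ∞-category of hypersheaves on an ordinary site is equivalent to the ∞-category of sheaves on another ordinary site.*

**Theorem D.** *The ∞-topos of parametrized spectra is not equivalent to $\mathrm{Sh}(D,\tau)$ for any small ∞-site in which $D$ has pullbacks.*

Finally, **Theorem E** (§8) extends Theorem A to left exact localizations of presheaf $(\infty,n)$-categories, for all $n$.

### The idea

Suppose we want to invert a map $f:x\to y$. We enlarge the indexing category so that $f$ becomes an infinite composite
$$x=E(0)\to E(1)\to E(2)\to\cdots\to E(\infty)=y .$$
At each object of the new category this sequence is a step function: it is constant at $x$, jumps once by $f$, and is then constant at $y$. The objects at which the jump occurs after any given time are declared to form a cover. Sheafification then inverts every finite stage, and hence inverts $f$. A finiteness condition, which can always be arranged (§3), ensures that the resulting topos is the one we want.

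## 2. Conventions and two lemmas

We write $\mathcal S$ for the ∞-category of spaces. A space is *finite* if it has the homotopy type of a finite CW complex. *Lex* means preserving finite limits. Directed posets are nonempty.

It is convenient to use covariant functors. Put $P(K)=\mathrm{Fun}(K,\mathcal S)=\mathrm{PSh}(K^{op})$ and $h_k=\mathrm{Map}(k,-)$. For a functor $u$, restriction $u^*$ has adjoints $u_!\dashv u^*\dashv u_*$, and $u_!h_k=h_{uk}$.

A *localization* is an accessible reflective full subcategory $\mathcal X\subseteq P(K)$. The maps inverted by its reflection $L$ are the *$L$-equivalences*. A set of maps *presents* $\mathcal X$ if $\mathcal X$ consists of the objects local for these maps. Every localization is presented by a set. A colimit-preserving functor that inverts such a set inverts all $L$-equivalences [HTT, §5.5.4].

We use the following standard facts [HTT, §6.2.2]. Let $\rho$ be a lex colimit-preserving functor from $P(C)$ to an ∞-topos. The subobjects $R\subseteq h_c$ inverted by $\rho$ are the covering sieves of a topology $\tau_\rho$ on $C^{op}$. Sheafification for $\tau_\rho$ is lex. It inverts every monomorphism inverted by $\rho$, since a map is the colimit of its base changes to the objects $h_c$.

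**Lemma 2.1.** *Let $p:C\to K$ be a functor, and let $L:P(K)\to\mathcal X$ and $a:P(C)\to\mathcal Y$ be localizations. Put $\rho=Lp_!$. Suppose that:*

* *(a) $L$ inverts the counit $p_!p^*\to \mathrm{id}$;*
* *(b) $\rho$ inverts the $a$-equivalences;*
* *(c) $ap^*$ inverts the $L$-equivalences;*
* *(d) $a$ inverts the unit $h_c\to p^*h_{pc}$ for every $c\in C$.*

*Then $p^*$ restricts to an equivalence $\mathcal X\simeq\mathcal Y$.*

*Proof.* By (a), the right adjoint $p^*|_{\mathcal X}$ of $\rho$ is fully faithful. Its essential image therefore consists of the objects local for the maps inverted by $\rho$. The functors $a$ and $ap^*p_!$ preserve colimits, so (d) gives $a\simeq ap^*p_!$. By (c), $a$ then inverts every map inverted by $\rho$. Together with (b), this shows that $a$ and $\rho$ invert the same maps, so they have the same local objects. ∎

Let $J$ be a directed poset and $d:C\to J$ a functor. For $j\in J$, let $U_j\in P(C)$ be the subterminal object that is a point where $d(c)\ge j$ and empty elsewhere. We use three terms:

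* The *tail sieves* are the monomorphisms $U_j\times h_c\to h_c$.
* A *tail sheaf* is an object local for all tail sieves.
* A map is a *tail equivalence* if, for some $j$, it is an equivalence at every $c$ with $d(c)\geq j$.

**Lemma 2.2.** *The reflection $a$ onto the tail sheaves inverts all tail equivalences.*

*Proof.* The functor $U_j\times-$ preserves colimits, so $a$ inverts $U_j\times F\to F$ for every $F$. If $w$ is a tail equivalence, then $U_j\times w$ is an equivalence for some $j$. ∎

## 3. Presentations by pointwise finite maps

Call an object of $P(K)$ *pointwise finite* if all its values are finite spaces. Call a map pointwise finite if its source and target are.

**Lemma 3.1.** *For every small ∞-category $K$ there is a functor $q:K_1\to K$ such that $K_1$ is small with finite mapping spaces, $q_!$ is lex, and $q^*$ is fully faithful.*

*Proof.* Model $K$ by a small simplicial category $\mathbf K$. Let $G$ be the disjoint union of the sets of simplices of all its mapping complexes, and let $I$ be the poset of finite subsets of $G$. For $i\in I$, let $\langle i\rangle(k,k')\subseteq\mathbf K(k,k')$ be the simplicial subset generated by those elements of $i$ that lie in $\mathbf K(k,k')$. It is a finite simplicial set, and it is empty for all but finitely many pairs $(k,k')$.

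For $m\ge0$, let $\mathbf K^{i,m}(k,k')$ be the union of the images of the composition maps
$$\langle i\rangle(k_0,k_1)\times\dots\times\langle i\rangle(k_{r-1},k_r)\to\mathbf K(k,k'),\qquad 0\le r\le m,\quad k_0=k,\quad k_r=k'.$$
The case $r=0$ contributes the identity when $k=k'$. Each $\mathbf K^{i,m}(k,k')$ is a finite simplicial set.

Define a simplicial subcategory $\mathbf K_1\subseteq I\times\mathbf K$, containing all objects, by
$$\mathbf K_1\big((i,k),(i',k')\big)=\mathbf K^{\,i',\,|i'|-|i|}(k,k')\qquad\text{for } i\subseteq i'.$$
It is closed under composition, because the bounds on $r$ add. Let $K_1$ be the associated ∞-category and $q:K_1\to K$ the projection. The mapping spaces of $K_1$ are finite.

For each $k$, the identity of $k$ defines a functor $I\to K_1$, $i\mapsto(i,k)$, whose composite with $q$ is constant. The unit $F\to q^*q_!F$ therefore induces a map
$$\operatorname{colim}_{i\in I}F(i,k)\longrightarrow (q_!F)(k),$$
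natural in $F\in P(K_1)$. It is an equivalence for $F=h_{(i_0,k_0)}$, because $\mathbf K(k_0,k)$ is the directed union of the complexes $\mathbf K_1((i_0,k_0),(i,k))$. Both sides preserve colimits in $F$, so it is always an equivalence.

Since $I$ is directed, $q_!$ is lex. Taking $F=q^*H$ shows that the counit $q_!q^*H\to H$ is an equivalence. ∎

**Proposition 3.2.** *Let $\mathcal X\subseteq P(K)$ be a lex localization. There is a functor $K_2\to K$ such that restriction identifies $\mathcal X$ with a lex localization of $P(K_2)$ presented by pointwise finite maps.*

*Proof.* By Lemma 3.1 we may assume that $K$ has finite mapping spaces. Let $\{g_s\}$ present $\mathcal X$.

Regard $g_s$ as an object of $P([1]\times K)$. It is a colimit, over a directed poset $I_s$, of finite colimits of corepresentables. These are pointwise finite. The poset $I=\prod_sI_s$ is directed, and each projection $I\to I_s$ is cofinal.

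Put $K_2=I\times K$, with projection $v:K_2\to K$. The functor $v_!=\operatorname{colim}_I$ is lex, and $v^*$ is fully faithful. By the previous paragraph there are pointwise finite maps $f_s$ in $P(K_2)$ with $v_!f_s\simeq g_s$.

Since $I$ is weakly contractible, the essential image of $v^*$ consists of the objects local for the maps $h_{(i',k)}\to h_{(i,k)}$, $i\le i'$. These maps are pointwise finite. Moreover, $v^*H$ is $f_s$-local if and only if $H$ is $g_s$-local. So these maps and the $f_s$ together present $v^*\mathcal X$, whose reflection $Lv_!$ is lex. ∎

## 4. Proof of Theorem A

By Proposition 3.2 it suffices to prove the following.

**Theorem 4.1.** *Let $L:P(K)\to\mathcal X$ be a lex localization presented by pointwise finite maps $f_s:x_s\to y_s$, $s\in\Sigma$. There are a small ∞-category $C$, a directed poset $J$, and functors $d:C\to J$ and $p:C\to K$, such that $p^*$ identifies $\mathcal X$ with the tail sheaves. Moreover, the tail sheaves are the sheaves for a Grothendieck topology on $C^{op}$.*

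After adding copies of the identity of the empty functor, we may assume that $\Sigma$ is infinite.

### 4.1. Step functions

For a map of spaces $e:x\to y$ and an arrow $g:F\to G$ in a complete ∞-category, put
$$\langle e,g\rangle=F^{x}\times_{G^{x}}G^{y}.$$
When $g$ is a map of spaces, this is the space of commutative squares from $e$ to $g$. If $x$ and $y$ are finite, then $\langle e,-\rangle$ commutes with every lex functor. This is the only way in which finiteness will be used.

Let $T$ be the ordered set $\{0<1<2<\dots<\infty\}$. For a diagram $D$ indexed by $T$, write $D(0,t)$ for the arrow $D(0)\to D(t)$.

For $1\le m\le\infty$, let $e[m]:T\to\mathcal S$ have value $x$ for $t<m$ and value $y$ for $t\ge m$, with transition map $e$. Thus $e[m]$ is the composite of $e:[1]\to\mathcal S$ with a map $T\to[1]$, and $e[m](0,\infty)=e$. It is also the left Kan extension of $e$ along the map $[1]\to T$ with image $\{0,m\}$. Hence, naturally in $D$,
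$$\mathrm{Map}(e[m],D)\simeq\langle e,D(0,m)\rangle. \tag{1}$$
Under (1), restriction to $\{0,\infty\}$ is the map induced by $D(0,m)\to D(0,\infty)$.

### 4.2. The site

The maps $f_s$ define a functor $K\to\prod_{s}\mathrm{Fun}([1],\mathcal S)$. Form the pullback of ∞-categories
$$M=K\times_{\prod_s\mathrm{Fun}([1],\mathcal S)}\prod_{s}\mathrm{Fun}(T,\mathcal S)$$
along restriction to $\{0,\infty\}$. An object of $M$ consists of $k\in K$, diagrams $D_s:T\to\mathcal S$, and equivalences $D_s(0,\infty)\simeq f_s(k)$.

Let $J$ be the poset of finite subsets of $\Sigma$. For $j\in J$ put
$$m_s(j)=\begin{cases}|j|& s\in j,\\ \infty& s\notin j.\end{cases}$$
Define $C\subseteq J\times M$ to be the full subcategory on the objects
$$(j,k):=\Big(j,\ k,\ \big(f_s(k)[m_s(j)]\big)_{s\in\Sigma}\Big),\qquad j\in J,\ k\in K.$$
It is essentially small. It comes with:

* projections $d:C\to J$ and $p:C\to K$, and the functor $\gamma=(d,p):C\to J\times K$;
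* for each $j$, a functor $i_j:K\to C$, $k\mapsto(j,k)$;
* for each $s$, a tautological diagram $E_s:T\to P(C)$, where $E_s(t)$ sends an object of $C$ to its space $D_s(t)$.

By construction $E_s(0,\infty)\simeq p^*f_s$.

We now compute $h_c$ for $c=(j,k)$. Functoriality of the $f_s$ gives a map
$$\theta:h_k\to\prod_{s\in j}\langle f_s(k),f_s\rangle$$
in $P(K)$. Mapping spaces in a pullback of ∞-categories are pullbacks of mapping spaces. By (1), we obtain a pullback square in $P(C)$:
$$\begin{array}{ccc}
h_c&\longrightarrow&\prod_{s\in j}\langle f_s(k),E_s(0,|j|)\rangle\\
\downarrow&&\downarrow\\
U_j\times p^*h_k&\longrightarrow&\prod_{s\in j}\langle f_s(k),E_s(0,\infty)\rangle .
\end{array}\tag{2}$$
The bottom map is the projection followed by $p^*\theta$. The factors with $s\notin j$ have been omitted, since for them $m_s(j)=\infty$ and the right vertical map is the identity. The remaining products are finite. The left vertical map is the unit $h_c\to\gamma^*\gamma_!h_c$, because $\gamma^*h_{\gamma c}=U_j\times p^*h_k$.

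### 4.3. Identification of the sheaves

Let $a:P(C)\to\mathcal Y$ be the reflection onto the tail sheaves, and put $\rho=Lp_!$. We verify the hypotheses of Lemma 2.1.

**Step 1: for each $l\in J$, the functor $Li_l^*$ inverts the unit $F\to\gamma^*\gamma_!F$.**

All the functors involved preserve colimits, so we may take $F=h_c$ with $c=(j,k)$. The functor $i_l^*$ sends $E_s(|j|)\to E_s(\infty)$ either to $f_s$ or to the identity of $y_s$. So $Li_l^*$ inverts this map. Since $Li_l^*$ is lex and the spaces $x_s(k),y_s(k)$ are finite, it inverts the right vertical map of (2). It therefore inverts the left one.

**Step 2: $\rho$ is lex, and (a) and (b) hold.**

Let $\mathrm{pr}:J\times K\to K$ be the projection. Since $p_!=\mathrm{pr}_!\gamma_!$, we have
$$\rho F\simeq\operatorname{colim}_{l\in J}L\big((\gamma_!F)(l,-)\big).$$
By Step 1, the $l$-th term is equivalent to $Li_l^*F$, naturally in $F$. Thus $\rho$ is a filtered colimit of lex functors into an ∞-topos, and is lex. A tail equivalence is inverted by the $l$-th term for all sufficiently large $l$, so it is inverted by $\rho$. In particular $\rho$ inverts the tail sieves, which gives (b).

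Let $G\in P(J\times K)$. The composite $\gamma^*G\to\gamma^*\gamma_!\gamma^*G\to\gamma^*G$ is the identity. By Step 1, the counit $(\gamma_!\gamma^*G)(l,-)\to G(l,-)$ is therefore an $L$-equivalence for every $l$. Take $G=\mathrm{pr}^*H$ and pass to the colimit over $J$. This shows that $p_!p^*H\to H$ is an $L$-equivalence, which is (a).

**Step 3: (c) holds.**

Fix $s\in\Sigma$. For finite $t$, the map $E_s(0)\to E_s(t)$ is an equivalence at every $(l,k)$ with $|l|>t$, because then $m_s(l)>t$. Since $\Sigma$ is infinite, it is a tail equivalence.

The map $\operatorname{colim}_{t<\infty}E_s(t)\to E_s(\infty)$ is an equivalence at every $(l,k)$ with $s\in l$, because then $m_s(l)<\infty$. So it too is a tail equivalence. By Lemma 2.2,
$$aE_s(0)\xrightarrow{\ \simeq\ }\operatorname{colim}_{t<\infty}aE_s(t)\xrightarrow{\ \simeq\ }aE_s(\infty).$$
The composite is $ap^*f_s$. Since $ap^*$ preserves colimits and the $f_s$ present $\mathcal X$, this proves (c).

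**Step 4: (d) holds.**

Fix $c=(j,k)$. Let $A\to h_k$ be the base change along $\theta$ of
$$\prod_{s\in j}\langle f_s(k),\mathrm{id}_{x_s}\rangle\longrightarrow\prod_{s\in j}\langle f_s(k),f_s\rangle .$$
This map is an $L$-equivalence, because $L$ is lex and inverts each $f_s$, and the spaces $x_s(k),y_s(k)$ are finite.

We have $p^*\mathrm{id}_{x_s}=E_s(0,0)$. The maps $E_s(0,0)\to E_s(0,|j|)\to E_s(0,\infty)$ and the square (2) therefore give maps
$$U_j\times p^*A\longrightarrow h_c\longrightarrow p^*h_k,$$
of which the second is the unit. The first is a tail equivalence, since it is an equivalence at every $(l,k')$ with $|l|>|j|$. The composite also factors as
$$U_j\times p^*A\to p^*A\to p^*h_k,$$
so $a$ inverts it by Lemma 2.2 and (c). Hence $a$ inverts the unit.

**Conclusion.** By Lemma 2.1, $p^*$ restricts to an equivalence $\mathcal X\simeq\mathcal Y$. Since $\rho$ is lex, it defines a topology $\tau_\rho$ on $C^{op}$. The tail sieves are covering sieves, so every $\tau_\rho$-sheaf lies in $\mathcal Y$. Conversely, every object of $\mathcal Y=p^*\mathcal X$ is local for all maps inverted by $\rho$, and so is a $\tau_\rho$-sheaf. Thus $\mathcal Y=\mathrm{Sh}(C^{op},\tau_\rho)$. This proves Theorem 4.1 and Theorem A. ∎

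## 5. Proof of Corollary B

The following lemma is known [HTT, §6.3.3]. We recall the argument because we use it again in §8.

**Lemma 5.1.** *A small intersection of lex localizations of an ∞-topos is a lex localization.*

*Proof.* Let $R_j$, $j\in J$, be the reflections, viewed as endofunctors. Choose a regular cardinal $\kappa>|J|$ such that all $R_j$ preserve $\kappa$-filtered colimits. Choose a sequence $(j_\alpha)_{\alpha<\kappa}$ in which each $j$ occurs cofinally often. Put $F_0=F$ and $F_{\alpha+1}=R_{j_\alpha}F_\alpha$, and take colimits at limit stages.

For each $j$, the object $F_\kappa$ is a $\kappa$-filtered colimit of $R_j$-local objects, hence is $R_j$-local. The map $F\to F_\kappa$ induces an equivalence on maps into any object of the intersection. So $F\mapsto F_\kappa$ is the reflection. It is accessible, and it is lex because filtered colimits commute with finite limits. ∎

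**(1) ⇒ (2).** By §§3–4, $\mathcal X$ is the category of tail sheaves for some $d:C\to J$. For fixed $j$, the objects local for all $U_j\times h_c\to h_c$ form the open subtopos defined by $U_j$. The tail sheaves are the intersection of these subtopoi.

**(2) ⇒ (3).** An open subtopos of a presheaf ∞-topos is a slice of it, hence a presheaf ∞-category. The intersection is the limit of the open subtopoi along their inclusions, which are right adjoints. Such a limit is the colimit in $\mathrm{Pr}^L$ along the left adjoints [HTT, 5.5.3.4, 5.5.3.18].

**(3) ⇒ (1).** We may index the diagram by a directed poset $J$. Let $\mathcal E\to J$ be the associated presentable fibration. For $i\le l$, let $G_{il}:\mathcal E_l\to\mathcal E_i$ be the right adjoint of the transition functor. Then $\mathcal X$ is the ∞-category of cartesian sections, that is, of sections $\sigma$ for which each $\sigma(i)\to G_{il}\sigma(l)$ is an equivalence.

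The ∞-category $\Gamma$ of all sections is presentable, and its limits and colimits are computed fibrewise [HTT, 5.5.3.17, 5.1.2.2]. It therefore satisfies the Giraud axioms [HTT, 6.1.0.6] and is an ∞-topos. Restriction of sections to $J_{\ge j}$ is lex and has a fully faithful right adjoint, given by relative right Kan extension. The resulting lex localization of $\Gamma$ is
$$(R_j\sigma)(i)=\lim_{l\ge i,\ l\ge j}G_{il}\,\sigma(l).$$
A cartesian section is $R_j$-local, since the index poset is directed and so weakly contractible. Conversely, if $\sigma$ is $R_j$-local for all $j$, then taking $j\ge i$ gives $\sigma(i)\simeq G_{ij}\sigma(j)$. So $\mathcal X$ is the intersection of these localizations, and Lemma 5.1 applies. ∎

## 6. Ordinary sites: proof of Theorem C

The category $C$ of §4 need not be an ordinary category even when $K$ is, so we use a different construction.

Call a simplicial set *homotopy discrete* if each of its components is weakly contractible. The empty simplicial set is allowed. For a finite simplicial set $B$, let $B\subseteq B^+$ be the mapping cylinder of $B\to\pi_0B$. For a map $b:B\to Z$, let $\mathrm{Fact}(b)$ be the ordinary category of factorizations $B\to B'\to Z$ of $b$ with $B'$ finite and homotopy discrete.

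**Lemma 6.1.** *If $Z$ is a Kan complex, the classifying space $|\mathrm{Fact}(b)|$ is equivalent to the space $\mathrm{Map}_B(B^+,Z)$ of maps under $B$. The equivalence is natural in $Z$ under $B$.*

*Proof.* Let $N$ be the category of finite homotopy discrete simplicial sets $B'$ under $B$ such that $B\to B'$ is a monomorphism and is bijective on $\pi_0$. Let $N/Z\subseteq\mathrm{Fact}(b)$ be the full subcategory where $B'\in N$.

Sending $B'$ to the mapping cylinder of $B\to B'\times_{\pi_0B'}\pi_0B$ defines a functor $\mathrm{Fact}(b)\to N/Z$ with a natural map to the identity. So $|N/Z|\simeq|\mathrm{Fact}(b)|$. For $Z=\Delta^0$, the category $\mathrm{Fact}(b)$ has a terminal object. Hence $N$ is weakly contractible.

If $B'\in N$, then the relative cylinder $(B'\times\Delta^1)\amalg_{B\times\Delta^1}B$ lies in $N$ and receives two natural maps from $B'$. It follows that $Z\mapsto|N/Z|$ sends maps that are homotopic relative to $B$ to homotopic maps. In particular $|N/Z|\to|N/Z^{\Delta^r}|$ is an equivalence for every $r$. Taking colimits in $\mathcal S$, we obtain
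$$|N/Z|\simeq\operatorname*{colim}_{[r]\in\Delta^{op}}\ \operatorname*{colim}_{B'\in N^{op}}\mathrm{Hom}_B(B',Z^{\Delta^r})\simeq\operatorname*{colim}_{B'\in N^{op}}\mathrm{Map}_B(B',Z).$$
Every map in $N$ is a weak equivalence between cofibrant objects under $B$, so the last diagram sends all maps to equivalences. As $N$ is weakly contractible, its colimit is its value at $B^+$. ∎

Now let $K$ be an ordinary category and $L:P(K)\to\mathcal X$ a lex localization. By base change, $\mathcal X$ is presented by a set of maps with corepresentable targets. Let $f:x\to y$ be their coproduct. Each of them is a base change of $f$. So a lex colimit-preserving functor that inverts $f$ inverts all $L$-equivalences. The functor $y$ is set-valued, and therefore $Lx\simeq Ly$ is $0$-truncated.

Represent $x$ by a functor $X$ from $K$ to Kan complexes [HTT, 4.2.4.4]. Let $C'$ be the ordinary category of triples $(k,B,b)$, where $k\in K$, $B$ is a finite simplicial set, and $b:B\to X(k)$. A morphism is a pair $(g:k\to k',\ \varphi:B\to B')$ with $b'\varphi=X(g)b$. Let $u:C\to C'$ be the inclusion of the full subcategory where $B$ is homotopy discrete.

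The projections $q:C'\to K$ and $p=qu$ are opfibrations, so $q_!$ and $p_!$ are computed by colimits over the fibres. The fibres of $q$ are filtered, so $q_!$ is lex and $q_!q^*\simeq\mathrm{id}$. The fibres of $p$ have initial objects, so $p_!p^*\simeq\mathrm{id}$. This gives condition (a) of Lemma 2.1.

**Claim.** *For every $F\in P(C')$, the natural map $p_!u^*F\to q_!F$ is an $L$-equivalence.*

Both sides preserve colimits, so we may take $F=h_{(k_0,B,b)}$. At $k$, the map is then the projection
$$\coprod_{g:k_0\to k}|\mathrm{Fact}(X(g)b)|\longrightarrow K(k_0,k).$$
By Lemma 6.1, this is the base change of $x^{B^+}\to x^B$ along $b:h_{k_0}\to x^B$. The complexes $B$ and $B^+$ are finite and have the same components, and $Lx$ is $0$-truncated. So $L$ inverts $x^{B^+}\to x^B$, and the claim follows.

By the claim, $\rho=Lp_!\simeq Lp_!u^*u_*\simeq Lq_!u_*$. Hence $\rho$ is lex. Let $a$ be sheafification for $\tau_\rho$. Condition (b) holds by definition. We also have:

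$(*)$ *If $\rho$ inverts a map $w$ of set-valued functors, then so does $a$.*

Indeed, the diagonal of $w$ and the inclusion of its image are monomorphisms inverted by $\rho$, hence by $a$. So $a(w)$ is both a monomorphism and an effective epimorphism.

The unit $h_c\to p^*h_{pc}$ is a map of set-valued functors, and $p_!$ inverts it by the triangle identity. So $(*)$ gives condition (d).

It remains to prove (c). Let $\mathbf B$ be the functor $(k,B,b)\mapsto B$ on $C'$, and let $\beta:\mathbf B\to q^*X$ be the tautological map. Each $X(k)$ is the filtered colimit of the finite simplicial sets over it, so $q_!$ inverts $\beta$ in every simplicial degree. By the claim and $(*)$, $a$ inverts $u^*\beta$ in every degree. Geometric realization gives
$$a|u^*\mathbf B|\simeq ap^*x .$$
The functor $|u^*\mathbf B|$ is $0$-truncated by the definition of $C$. Hence $ap^*x$ is $0$-truncated. Since $ap^*$ commutes with truncation [HTT, 5.5.6.28], it inverts $x\to\pi_0x$.

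The remaining map $\pi_0x\to y$ is a map of set-valued functors inverted by $L\simeq\rho p^*$. By $(*)$ it is inverted by $ap^*$. So $ap^*$ inverts $f$, which proves (c).

Lemma 2.1 now gives $\mathcal X\simeq\mathrm{Sh}(C^{op},\tau_\rho)$. ∎

## 7. Pullbacks cannot be required: proof of Theorem D

Let $\mathcal F$ be the ∞-category of finite pointed spaces. Let $\mathcal T\subseteq P(\mathcal F)$ consist of the excisive functors, those sending pushouts to pullbacks. This is the ∞-topos of parametrized spectra; the example is due to Biedermann and Rezk (see [Ho]). Let $\mathcal T_2\subseteq P(\mathcal F\times\mathcal F)$ consist of the functors that are excisive in each variable. Both are lex localizations, with Goodwillie's reflections $P_1$ and $P_{1,1}$ [HA, §§6.1.1, 6.1.3].

Define $r_1,r_2:\mathcal T_2\to\mathcal T$ by $r_1G=G(-,*)$ and $r_2G=G(*,-)$. Let $\pi_1^*,\pi_2^*:\mathcal T\to\mathcal T_2$ be restriction along the two projections. Because $*$ is a zero object of $\mathcal F$, the functor $\pi_i^*$ is both left and right adjoint to $r_i$, and $\pi_i^*r_iG$ is naturally a retract of $G$. In particular, $r_i$ preserves limits and colimits.

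A monomorphism $F\to G$ in $\mathcal T$ that is an equivalence at $*$ is an equivalence. This follows from the formula $F(A)\simeq F(*)\times_{F(\Sigma A)}F(*)$ and the same formula for $G$. Applying this in the second variable, we see that *a monomorphism in $\mathcal T_2$ inverted by $r_1$ is an equivalence*.

Theorem D follows from the next two lemmas.

**Lemma 7.1.** *If $\mathcal T\simeq\mathrm{Sh}(D,\tau)$ and $D$ has pullbacks, then there is a lex colimit-preserving functor $\sigma:\mathcal T\to\mathcal T_2$ with $r_1\sigma\simeq r_2\sigma\simeq\mathrm{id}$.*

*Proof.* The formula $(eF)(A,B)=F(A\vee B)$ defines a lex functor $e:\mathcal T\to\mathcal T_2$ with $r_ie\simeq\mathrm{id}$. We use the site to replace it by one that also preserves colimits.

Let $a:\mathrm{PSh}(D)\to\mathcal T$ be sheafification, and identify objects of $D$ with representables. Evaluation at $*$ preserves colimits in $\mathcal T$, since it is left adjoint to the formation of constant functors. So $a(d)(*)$ is nonempty for some $d\in D$. A point of this space gives a map $1\to a(d)$, because $*$ is initial in $\mathcal F$.

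Let $a':\mathrm{PSh}(D_{/d})\simeq\mathrm{PSh}(D)_{/d}\to\mathcal T$ be $a$ followed by pullback along $1\to a(d)$. It is lex and preserves colimits. The ∞-category $D_{/d}$ has finite limits, and the restriction of $ea'$ to it is lex. By [HTT, 6.1.5.2], this restriction extends to a lex colimit-preserving functor $b':\mathrm{PSh}(D_{/d})\to\mathcal T_2$. We have $r_ib'\simeq a'$, since both sides preserve colimits and agree on $D_{/d}$.

Put $b(F)=b'(F\times d)$. Then $b:\mathrm{PSh}(D)\to\mathcal T_2$ is lex, preserves colimits, and satisfies $r_ib\simeq a$. It sends each covering sieve to a monomorphism inverted by $r_1$, hence to an equivalence. So $b\simeq\sigma a$, and $\sigma$ has the required properties. ∎

**Lemma 7.2.** *No such functor $\sigma$ exists.*

*Proof.* Lex colimit-preserving functors preserve smash products of pointed objects. Let $Z\in\mathcal T$ be the pointed object $P_1(A\mapsto A)$. Then $Z\wedge Z\simeq P_1(A\mapsto A\wedge A)$. Its value at $A$ is
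$$\operatorname{colim}_m\Omega^m(\Sigma^mA\wedge\Sigma^mA),$$
which is contractible because the $m$-th term is $(m-1)$-connected. So $Z\wedge Z\simeq1$.

If $\sigma$ exists, then $W=\sigma Z$ satisfies $W\wedge W\simeq1$. Both $\pi_1^*Z$ and $\pi_2^*Z$ are pointed retracts of $W$. Hence $\pi_1^*Z\wedge\pi_2^*Z\simeq1$.

On the other hand, $\pi_i^*P_1\simeq P_{1,1}\pi_i^*$, as one sees by comparing right adjoints. Therefore
$$\pi_1^*Z\wedge\pi_2^*Z\simeq P_{1,1}\big((A,B)\mapsto A\wedge B\big).$$
The map $A\wedge B\to\Omega^\infty\Sigma^\infty(A\wedge B)$ has target in $\mathcal T_2$, so it factors through this object. At $A=B=S^0$ it is not constant on $\pi_0$. This is a contradiction. ∎

## 8. Stacks of $(\infty,n-1)$-categories

Fix $n\ge1$. Let $\mathcal V$ be the cartesian closed ∞-category of small $(\infty,n-1)$-categories, so that $(\infty,n)$-categories are $\mathcal V$-enriched ∞-categories. In this section $P(K)=\mathrm{Fun}_{\mathcal V}(K,\mathcal V)$.

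Following the pattern of Street's definition, call an $(\infty,n)$-category an *$(\infty,n)$-topos* if it is an accessible enriched localization of some $P(K)$, with $K$ small, whose reflection preserves finite limits and cotensors by compact objects of $\mathcal V$. For $n=1$ this is an ∞-topos. For $n=2$, Abellán and Martini [AM] use a weaker exactness condition based on oriented pullbacks. We make no claim about their notion.

Let $d:C\to J$ be a functor from a small $(\infty,n)$-category to a directed poset. Call $F\in P(C)$ a *tail stack* if it satisfies descent for the tail sieves. This means that
$$F(c)\to\mathrm{Hom}_{P(C)}(U_j\times h_c,F)$$
is an equivalence in $\mathcal V$ for all $c$ and $j$.

**Theorem E.** *An $(\infty,n)$-category is an $(\infty,n)$-topos if and only if it is equivalent to the tail stacks for some $d:C\to J$.*

We use the following standard facts.

**(E1)** [GH, Hi]. Limits of enriched ∞-categories induce limits of Hom objects. Limits, colimits, tensors and cotensors in $P(K)$ are pointwise, and the Yoneda lemma holds. Restriction $u^*$ has enriched adjoints, and $u_!(v\times h_k)\simeq v\times h_{uk}$ for $v\in\mathcal V$.

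**(E2)** [Re, Ha]. $\mathcal V$ is modelled by a cartesian left Bousfield localization of the injective model structure on simplicial presheaves on $\Theta_{n-1}$. Every small $\mathcal V$-category is modelled by a category strictly enriched in these presheaves. The objects of $\Theta_{n-1}$ are compact generators of $\mathcal V$.

**(E3)** [Be, BR]. Finitely generated presheaves of sets on $\Theta_{n-1}\times\Delta$ are closed under finite products, by the shuffle decomposition. They are finite cell complexes, because this category is an elegant Reedy category. Hence they represent compact objects of $\mathcal V$.

It follows that the compact objects of $\mathcal V$ are closed under finite products. So filtered colimits in $\mathcal V$ commute with cotensors by compact objects, as well as with finite limits. The same is then true in every $(\infty,n)$-topos.

*Proof of Theorem E.* In this proof, "lex" includes preservation of cotensors by compact objects, and "finite space" is replaced by "compact object of $\mathcal V$".

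Suppose first that $d:C\to J$ is given. Let $R_j$ be restriction to $d^{-1}(J_{\ge j})$ followed by right Kan extension. Then $(R_jF)(c)=\mathrm{Hom}(U_j\times h_c,F)$, and $R_j$ is an accessible lex localization. The tail stacks are the objects local for every $R_j$. They are closed under cotensors, and the proof of Lemma 5.1 shows that their reflection is lex. So they form an $(\infty,n)$-topos.

For the converse we check that §§2–4 apply. The underlying ∞-category of $P(K)$ is compactly generated by the objects $v\times h_k$ with $v$ compact. Restriction and left Kan extension commute with $v\times-$, and the equivalences of an enriched localization are stable under $v\times-$. So every reduction to corepresentables remains valid. In particular Lemmas 2.1 and 2.2 hold, with $a$ the localization at the maps $v\times U_j\times h_c\to v\times h_c$. Its local objects are the tail stacks.

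*Lemma 3.1.* Take $\mathbf K$ to be a strict model as in (E2), and let $G$ be the set of all cells of its Hom presheaves. The presheaves $\mathbf K^{i,m}(k,k')$ are finite unions of images of finite products of finitely generated presheaves. By (E3) they represent compact objects. Directed unions are homotopy colimits in the model category. We thus obtain the same formula $(q_!F)(k)\simeq\operatorname{colim}_iF(i,k)$, and the same conclusions.

*Proposition 3.2.* Suppose $K$ has compact Hom objects. Then the generators $v\times h$ of $P([1]\times K)$ are pointwise compact, and so are their finite colimits. Every object is a directed colimit of such finite colimits. The proof applies once the maps $h_{(i',k)}\to h_{(i,k)}$ are replaced by their products with all compact objects of $\mathcal V$.

*Theorem 4.1.* Form $M$ and $C$ as $\mathcal V$-categories, using $\mathrm{Fun}(T,\mathcal V)$ and $\mathrm{Fun}([1],\mathcal V)$. Interpret $\langle e,g\rangle$ using cotensors. Formula (1) holds for Hom objects, because the Kan extension adjunction is enriched. The square (2) then follows from (E1).

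In Steps 1–4, the only property of $\langle f_s(k),-\rangle$ that we used is that it commutes with lex functors. This holds because $x_s(k)$ and $y_s(k)$ are compact. So $p^*$ induces an equivalence from the underlying ∞-category of $\mathcal X$ to that of the tail stacks. Since $p^*$ is enriched and preserves cotensors, it is an equivalence of $(\infty,n)$-categories. ∎

**Remark.** The sites constructed here are in general not subcanonical. We do not know whether every ∞-topos is the ∞-category of sheaves on a subcanonical site.

## References

[ABFJ] M. Anel, G. Biedermann, E. Finster, A. Joyal, *Left-exact localizations of ∞-topoi I: Higher sheaves*, Adv. Math. 400 (2022); *II: Grothendieck topologies*, arXiv:2201.01236.

[AM] F. Abellán, L. Martini, *(∞,2)-Topoi and descent*, arXiv:2410.02014.

[Be] C. Berger, *A cellular nerve for higher categories*, Adv. Math. 169 (2002).

[BR] J. Bergner, C. Rezk, *Reedy categories and the Θ-construction*, Math. Z. 274 (2013).

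[GH] D. Gepner, R. Haugseng, *Enriched ∞-categories via non-symmetric ∞-operads*, Adv. Math. 279 (2015).

[Ha] R. Haugseng, *Rectification of enriched ∞-categories*, Algebr. Geom. Topol. 15 (2015).

[Hi] V. Hinich, *Yoneda lemma for enriched ∞-categories*, Adv. Math. 367 (2020).

[Ho] M. Hoyois, *Topoi of parametrized objects*, arXiv:1611.02267.

[HA] J. Lurie, *Higher Algebra*, 2017.

[HTT] J. Lurie, *Higher Topos Theory*, Ann. of Math. Studies 170, 2009.

[MO] MathOverflow discussion, *Examples of (∞,1)-topoi that are not given as sheaves on a Grothendieck topology*.

[PW] D. Pronk, M. Warren, *Bicategorical fibration structures and stacks*, arXiv preprint, 2013.

[Re] C. Rezk, *A cartesian presentation of weak n-categories*, Geom. Topol. 14 (2010).

[St] R. Street, *Two-dimensional sheaf theory*, J. Pure Appl. Algebra 23 (1982); *Characterization of bicategories of stacks*, Lecture Notes in Math. 962 (1982).

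[Sz] R. Stenzel, *Notions of (∞,1)-sites and related formal structures*, arXiv:2306.06619.

[TV] B. Toën, G. Vezzosi, *Homotopical algebraic geometry I: Topos theory*, Adv. Math. 193 (2005).
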